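\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{reversaltheorem}[theorem]{Reversal Theorem}
\newtheorem*{ReversalTheorem}{Reversal Theorem~\ref{thm:main}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\FF}{\mathbb{F}_3}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title[Knot groups and tunnel numbers]
{Knots with the same group and\\ different tunnel numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 57K10}

\keywords{knot, tunnel number, knot group, connected sum, Heegaard splitting}

\begin{abstract}
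We prove that the group of a knot in $S^3$ does not determine its tunnel
number. There are pairs of knots with isomorphic groups whose tunnel numbers
differ by arbitrarily large amounts, and indeed by a fixed proportion. The
examples are connected sums, and they also show that reversing the
orientation of one summand can change the tunnel number by an arbitrarily
large amount.
\end{abstract}

\maketitle

\section*{Introduction}

The tunnel number $t(K)$ of a knot $K\subset S^3$ is the least number of arcs
that must be attached to $K$ to make its exterior a handlebody. A system of
$t$ tunnels gives a presentation of the knot group with $t+1$ generators and
$t$ relators, and it has long been asked whether $t(K)$ can be recovered from
the group. The usual candidates are the least number of generators and the
least number of relators.

In this paper we show that no invariant of the group can serve. Two knots may
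have isomorphic groups, and hence homotopy equivalent exteriors, while their
tunnel numbers are arbitrarily far apart.

The reason is easy to describe. In a connected sum, a tunnel of one summand
can sometimes do the work of a tunnel of the other. We arrange for this
sharing to be possible at three places along each summand. It can occur at
all three only if the places are met in compatible cyclic orders, and the
group does not see the cyclic order.

Section~\ref{sec:context} discusses earlier work, and
section~\ref{sec:summary} states the results and outlines the proof.

\section{Context of the work}
\label{sec:context}

Tunnel number one is by far the best understood case. S. Cho and
D. McCullough \cite{CM} organized the tunnels of all tunnel number one knots
into a single tree, and obtained from it a complete numerical classification
of these tunnels. Whether a knot appears in their tree at all depends only on
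its group. Indeed, a tunnel number one knot is prime \cite{Norwood}, and a
prime knot is determined by its group up to reflection
\cite{FW,Whitten,GL}.

Several conjectures have proposed that higher tunnel numbers are algebraic
as well. The Heegaard genus of the exterior of $K$ is $t(K)+1$, and
F. Waldhausen asked whether the Heegaard genus of a $3$-manifold equals the
rank of its fundamental group. M. Boileau and H. Zieschang \cite{BZ} found
Seifert fibered counterexamples, and T. Li \cite{Li} found hyperbolic ones by
gluing manifolds along annuli. The question for knots is recorded in
\cite[Remark~3.2]{Moriah}. J. Erbland and M. Gutierrez \cite{EG} considered
the related conjecture that $t(K)$ is the least number of relators. A
counterexample to one such formula would leave open the possibility of some
other formula. The underlying question is whether $t(K)$ is a function of the
group at all.

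Only composite knots can answer this in the negative. For an oriented knot
$J$, write $J^r$ for its reverse and $-J$ for the reverse of its mirror image.
A reflection of $S^3$ gives an isomorphism from the group of $J$ to that of
$-J$ which preserves the oriented meridian. Therefore
\textit{$J_1\# J_2$ and $J_1\#(-J_2)$ have isomorphic groups.} The square and
granny knots are the classical example.

Tunnel number is known to behave irregularly under connected sum. It can
exceed the sum of the tunnel numbers \cite{MSY}. K. Morimoto \cite{Morimoto}
discovered that it can be smaller than the sum, T. Kobayashi \cite{Kobayashi}
made the deficit arbitrarily large, and Li and R. Qiu \cite{LQ} showed that it
can be smaller than the tunnel number of a summand. These results compare a
sum with its summands. Here we compare two sums of the same summands.

\section{Summary of the results}
\label{sec:summary}

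Our main result is the following.

\begin{ReversalTheorem}
For every $n\geq 1$ there are oriented knots $K_1$ and $K_2$ in $S^3$ such that
\[ 20n-1\;\leq\; t(K_1\# K_2)\;\leq\; 20n+8\ , \]
while both $t(K_1\# K_2^r)$ and $t(K_1\#(-K_2))$ are at least $21n-14$.
\end{ReversalTheorem}

\begin{corollary}
For every $d$ there are two knots in $S^3$ with isomorphic groups whose tunnel
numbers differ by at least $d$.
\end{corollary}

\begin{corollary}
The tunnel number of a connected sum is not determined, even up to a bounded
additive error, by the unoriented knot types of the summands.
\end{corollary}

In particular, both formulas mentioned in section~\ref{sec:context} fail for
$K_1\#(-K_2)$ when $n\geq 23$, since its group has a presentation with at most
$20n+9$ generators and $20n+8$ relators.

The linear order of growth is the largest possible. Knots with isomorphic
groups have the same prime summands up to reflection and reversal
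\cite{FW,Whitten,GL}, and by work of M. Scharlemann and J. Schultens
\cite{SS1,SS2}, the tunnel number of a knot is within a universal factor of
the sum of the tunnel numbers of its prime summands. We do not determine the
best ratio, or the smallest tunnel number at which the phenomenon occurs.

The exteriors of $K_1$ and $K_2$ are stacks of tangle exteriors, which we call
blocks. Sections~\ref{sec:blocks} and~\ref{sec:distance} show how to make a
block so complicated that it contains no essential surface of small
complexity. Stacking tangles of large distance is a technique used by
R. Blair and M. Tomova~\cite{BT}.

The knots are constructed in section~\ref{sec:knots}. At three places, $K_1$
has $n$, $2n$, and $3n$ extra bridges. At three places, $K_2$ runs through
$n$, $2n$, and $3n$ pairs of handles of a handle decomposition of $S^3$. Arcs
of the latter kind are the ghost arcs of S. Taylor and Tomova \cite{TT}, and
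playing them against bridges is the idea behind Morimoto's examples. In
section~\ref{sec:upper} we match the three places and obtain the upper bound.

For the lower bounds, we untelescope an arbitrary minimal Heegaard splitting.
Sections~\ref{sec:chambers} and~\ref{sec:layers} show that its thin surfaces
are described by a system of arcs and circles in a pair of pants.
Section~\ref{sec:counting} counts the $1$-handles between the thin surfaces by
cohomology with local coefficients, in the spirit of M. Lustig and
Y. Moriah~\cite{LM}. The coefficients are chosen separately on each piece,
which allows the count to see more than the knot group. A planarity argument
in section~\ref{sec:planarity} completes the proof.

All manifolds are compact and orientable, and surfaces in $3$-manifolds are
properly imbedded unless they lie in the boundary.

\section{Blocks and barriers}
\label{sec:blocks}

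Let $R$ be a surface with no closed components and no disk components. A
\textit{half-block on $R$} is a connected $3$-manifold $W$ obtained from
$R\times[0,1]$ by attaching one or more $1$-handles to $R\times\{1\}$. Its
boundary consists of $R=R\times\{0\}$, the \textit{vertical annuli}
$\partial R\times[0,1]$, and a connected surface $\Sigma$. A
\textit{compressing curve} of $W$ is an essential simple closed curve in
$\Sigma$ that bounds a disk in $W$. Such a curve is never parallel into
$\partial\Sigma$. Let $\D(W)$ be the set of isotopy classes of compressing
curves.

\begin{definition}
A \textit{block} is a union $B=W_0\cup_\Sigma W_1$ of half-blocks on surfaces
$R_0$ and $R_1$, where $\Sigma$ has genus at least $2$. Its \textit{distance}
is the distance from $\D(W_0)$ to $\D(W_1)$ in the curve graph of $\Sigma$.
\end{definition}

\begin{definition}
Let $m\geq 0$. A $3$-manifold is an \textit{$m$-barrier} if it is irreducible,
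its boundary is incompressible, and every connected incompressible surface in
it with $\chi\geq -m$ is boundary-parallel.
\end{definition}

The next proposition is a version of the distance bounds of K. Hartshorn
\cite{Hartshorn} and of D. Bachman and S. Schleimer \cite{BS}. We include a
proof because our surfaces may cross the vertical annuli any number of times.
The averaging argument that deals with this is similar to one in~\cite{BCJTT}.

\begin{proposition}
For each $m$, every block of sufficiently large distance is an $m$-barrier.
\label{prop:barrier}
\end{proposition}

\begin{proof}
Suppose that $B$ is not an $m$-barrier. By the usual boundary-compression
argument, $B$ contains an essential surface $P$ with $\chi(P)\geq -m$. That is,
$P$ is a sphere bounding no ball, or a compressing disk for $\partial B$, or a
connected incompressible and boundary-incompressible surface that is not
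boundary-parallel. Take $P$ to be a sphere if possible, and otherwise a disk
if possible. Subject to this, minimize $k=|\partial P\cap\partial\Sigma|$. We
will bound the distance of $B$ in terms of $m$. It is enough to do so in the
arc and curve graph of $\Sigma$, since passing to the curve graph at most
doubles distances \cite[Lemma~2.2]{MM}.

Choose a sweepout $\varphi\colon B\to[0,1]$ whose levels $\Sigma_u$, $0<u<1$,
are copies of $\Sigma$, and for which $\varphi^{-1}(i)$ is $R_i$ together with
the extended cores of the $1$-handles of $W_i$. Arrange that $\partial P$ meets
the vertical annuli in $k$ vertical arcs, that $P$ is transverse to the cores,
and that $\varphi|_P$ is Morse over $(0,1)$ with distinct critical values. For
a regular value $u$, let $c(u)$ be the set of components of $P\cap\Sigma_u$
that are essential arcs or essential nonperipheral circles in $\Sigma_u$.

\smallskip\noindent
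\textit{Step 1: $c(u)$ is nonempty, and contains every arc of $P\cap\Sigma_u$.}
Suppose that some arc is inessential in $\Sigma_u$. From an outermost one we
obtain, after removing circles of intersection, a disk which meets $P$ only in
that arc and has the rest of its boundary in $\partial\Sigma_u$. If $P$ is a
disk, surgery along this disk produces a compressing disk with smaller $k$.
Otherwise, $P$ is boundary-incompressible and $\partial B$ is incompressible,
so $\partial P$ and $\partial\Sigma_u$ form a bigon. Both cases contradict the
choice of $P$.

Thus if $c(u)$ is empty, then $k=0$ and every circle of $P\cap\Sigma_u$ is
trivial or peripheral in $\Sigma_u$. Surgery on the trivial circles gives an
essential surface that misses $\Sigma_u$ outside a collar of
$\partial\Sigma_u$. It meets the cocore disks of the $1$-handles, extended to
$\Sigma_u$, only in circles, and these can be removed in the same way. What
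remains is an essential surface lying in a collar of $\partial B$, which is
impossible.

\smallskip\noindent
\textit{Step 2: counting saddles.}
Call a saddle \textit{essential} if no level circle adjacent to it bounds a
disk in $P$. For a subsurface $Q$ cut from $P$ by level curves, let $\chi'(Q)$
be $\chi(Q)$ minus half the number of vertical arcs in $\partial Q$. This is
additive under cutting along level curves. Each saddle has a neighborhood
bounded by nearby level curves, which has $\chi'=-1$ and at most four vertical
arcs. Remove these neighborhoods for the essential saddles, if there are any.
Each remaining piece has $\chi'\leq 0$, because a disk piece must have at
least two vertical arcs. So there are at most $m+k/2$ essential saddles.

\smallskip\noindent
\textit{Step 3: the distance bound.}
Say that a regular value $u$ is \textit{$i$-marked} if $P\cap\Sigma_u$ contains
a compressing curve of $W_i$, or if no critical value lies between $u$ and
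$i$. In either case $c(u)$ lies within distance $1$ of $\D(W_i)$. Choose a
$0$-marked value and a $1$-marked value with as few critical values between
them as possible. Level curves on the two sides of a single critical value can
be made disjoint in $\Sigma$. It therefore suffices to bound the distance
traveled by $c(u)$ across the open interval between the first and last of
these critical values. No value in this interval is marked. By an innermost
disk argument, any level circle in this interval that bounds a disk in $P$ is
trivial in $\Sigma_u$.

Suppose that $k>0$. Some vertical arc of $\partial P$ meets at most
$4(m+k/2)/k\leq 4m+2$ of the neighborhoods of essential saddles. Follow the
level arc that ends on it. Its isotopy class changes only at those saddles,
and each time by distance at most $1$.

Suppose that $k=0$, and consider a subinterval $[u',u'']$ containing no
essential saddle. In each component of $P\cap\varphi^{-1}[u',u'']$, all level
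circles that are nontrivial in $\Sigma$ are isotopic in $\Sigma$. Each
component reaches level $u'$ or level $u''$, and by Step~1 the components with
essential nonperipheral circles together meet every level. So some element of
$c(u')$ is within distance $1$ of some element of $c(u'')$. Since there are at
most $m$ essential saddles, the distance is again bounded in terms of~$m$.
\end{proof}

\section{Blocks of large distance}
\label{sec:distance}

We need to increase the distance of a block without changing the ambient
$3$-sphere, and without disturbing certain finite quotients. The method is
that of Kobayashi and J. Hempel \cite{Hempel}, as applied to knots by
Y. Minsky, Moriah, and Schleimer~\cite{MMS}. Bars denote closures in the space
$\PML(\Sigma)$ of projective measured laminations.

\begin{lemma}
If $W$ is one half of a block, then $\overline{\D(W)}\neq\PML(\Sigma)$.
\label{lem:notdense}
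\end{lemma}

\begin{proof}
For each foot of each $1$-handle, choose an arc in $R\times\{1\}$ that runs
from that foot to itself, misses the other feet, and is noncontractible in
$R$. The arcs can be made disjoint, by taking them along parallel copies of
circles of $\partial R$. Join them by two arcs along each handle, to form a
multicurve $\gamma$ in minimal position with the boundaries of the cocores.

A curve $\delta$ close enough to $\gamma$ in $\PML(\Sigma)$, when put in minimal
position with the cocore boundaries, contains a copy of each of the chosen
arcs. Suppose that $\delta$ bounds a disk in $W$. An outermost arc of
intersection with the cocores shows that $\delta$ has an arc from some foot to
itself which is contractible in $R$. By minimal position, this arc cuts off a
disk of $R$ containing another foot. The noncontractible arc of $\delta$ at
that foot cannot leave the disk, a contradiction. So
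$\gamma\notin\overline{\D(W)}$.
\end{proof}

\begin{proposition}
Let $W_0\cup_\Sigma W_1$ be a block, let $\Gamma$ be a finite group, and let
$m\geq 0$. There is a homeomorphism $\psi$ of $\Sigma$, fixing
$\partial\Sigma$ pointwise, such that:
\begin{enumerate}
\item $\psi$ becomes isotopic to the identity when $\partial\Sigma$ is capped
off with disks.
\item $f\circ\psi_*=f$ for every homomorphism $f\colon\pi_1(\Sigma)\to\Gamma$,
where the basepoint is a fixed point of $\partial\Sigma$.
\item The reglued block $W_0\cup_\psi W_1$ is an $m$-barrier.
\end{enumerate}
\label{prop:reglue}
\end{proposition}

\begin{proof}
Pushing a boundary circle around a filling loop gives a pseudo-Anosov class
satisfying~(1) \cite{Kra}, and its conjugates also satisfy~(1). The mapping
class group acts minimally on $\PML(\Sigma)$. So by lemma~\ref{lem:notdense}
there are conjugates $\psi_0$ and $\psi_1$, with attracting and repelling
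laminations $\lambda_i^+$ and $\lambda_i^-$, such that
\[ \lambda_0^+\notin\overline{\D(W_0)}\ ,\qquad
\lambda_1^-\notin\overline{\D(W_1)}\ ,\qquad
\lambda_1^+\neq\lambda_0^-\ . \]
For large $N$, the compact set $Y=\psi_1^N(\overline{\D(W_1)})$ is close to
$\lambda_1^+$, so it misses $\lambda_0^-$. Hence $\psi_0^{N'}(Y)$ converges to
$\lambda_0^+$ as $N'\to\infty$.

It follows that the distance from $\D(W_0)$ to $\psi_0^{N'}\psi_1^N\D(W_1)$
tends to infinity. Otherwise, paths of bounded length would subconverge to a
finite chain of laminations from $\lambda_0^+$ to $\overline{\D(W_0)}$, in which
consecutive terms have intersection number zero. But the only point of
$\PML(\Sigma)$ having intersection number zero with $\lambda_0^+$ is
$\lambda_0^+$ itself.

By proposition~\ref{prop:barrier}, $\psi=\psi_0^{N'}\psi_1^N$ satisfies~(3) for
large $N'$. There are only finitely many homomorphisms to $\Gamma$, so (2)
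holds if $N$ and $N'$ are sufficiently divisible.
\end{proof}

\section{The knots $K_1$ and $K_2$}
\label{sec:knots}

Fix $n\geq 1$, and put
\[ n_1=n\,,\quad n_2=2n\,,\quad n_3=3n\,,\quad n_0=n_4=0\,,\quad
h=7n\,,\quad m=42n\ . \]
Let $\widehat F$ be the closed surface of genus $h$, and let $F$ be
$\widehat F$ with two open disks removed.

\subsection*{Two kinds of block}
Take two vertical arcs $\alpha$ and $\beta$ in $\widehat F\times I$. Modify
$\alpha$ within a small ball so that it acquires $b\geq 1$ minima and $b$
maxima, in bridge position with respect to the middle level. The exterior of
the two arcs is a block, with $\Sigma$ the punctured middle level. Each half is
a half-block on the disjoint union of $F$ and $b$ annuli, and has $b$
$1$-handles. These annuli surround the minima or the maxima. The two copies of
$F$ are the \textit{bottom} and \textit{top} of the block.

Next take a trivial arc in a genus-$h$ handlebody, and give it one extra
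zigzag, so that it meets a surface parallel to the boundary in four points. Its
exterior is a block, called a \textit{cap.} The inner half is a half-block on
two annuli, with $h+1$ $1$-handles. The outer half is a half-block on $F$ and
an annulus, with one $1$-handle.

\subsection*{The model for $K_1$}
Write $S^3$ as the union of a genus-$h$ handlebody, three successive copies of
$\widehat F\times I$, and a second handlebody. Take the knot formed by a trivial
arc in each handlebody and vertical arcs $\alpha$ and $\beta$ in each product.
In the $j$-th product, tie $n_j$ small trefoils in $\alpha$, each with one
minimum and one maximum. The exterior is now a stack consisting of a cap,
blocks $B_1$, $B_2$, $B_3$ with $b=n_1$, $n_2$, $n_3$, and a second cap.

\subsection*{The model for $K_2$}
Write $S^3$ as the union of a genus-$h$ handlebody, cobordisms
$N_0,\ldots,N_3$, and a second genus-$h$ handlebody, as follows. The cobordism
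$N_j$ runs from a Heegaard surface $\widehat G_j$ of genus $h-n_j$ to a Heegaard
surface $\widehat G_{j+1}$ of genus $h-n_{j+1}$. To form it, enlarge the
unknotted handlebody bounded by $\widehat G_j$ by adding $n_j$ trivial
$1$-handles, and then fill $n_{j+1}$ of its old holes with $2$-handles. This is
possible because $n_j+n_{j+1}\leq h$. The $2$-handles do not run over the new
$1$-handles, so with any field coefficients
\begin{equation}
\dim H^1(N_j,\widehat G_j)=n_j\ ,\qquad
\dim H^1(N_j,\widehat G_{j+1})=n_{j+1}\ .
\label{eq:Nj}
\end{equation}

The knot meets each handlebody in a trivial arc. It meets $N_j$ in two vertical
arcs $\alpha$ and $\beta$, the cores of the $1$-handles extended down to
$\widehat G_j$, and the cocores of the $2$-handles extended up to
$\widehat G_{j+1}$. Thus $2n_j+2$ endpoints arrive at $\widehat G_j$ from each
side. Use an isotopy of $\widehat G_j$ to join $\beta$ to $\beta$, and to match
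the other endpoints at points $x_0,\ldots,x_{2n_j}$ in the following pattern:
\begin{enumerate}
\item From below, $\alpha$ ends at $x_0$, and the cocores join $x_{2i-1}$ to
$x_{2i}$.
\item From above, the cores join $x_{2i-2}$ to $x_{2i-1}$, and $\alpha$ starts
at $x_{2n_j}$.
\end{enumerate}
The result is a knot which passes through $x_0,\ldots,x_{2n_j}$ consecutively.

Removing the cores and cocores from $N_j$ leaves $\widehat F\times I$. After
giving $\alpha$ one zigzag, we may therefore regard the exterior of the knot in
$N_j$ as a block $P_j$ with $b=1$. Let $G_j$ be the part of $\widehat G_j$ in the
knot exterior. The bottom of $P_j$ is the union of $G_j$ and the $n_j$ annuli
around the cores. The top of $P_j$ is the union of $G_{j+1}$ and the $n_{j+1}$
annuli around the cocores. The exterior of the model is a stack consisting of a
cap, the blocks $P_0,\ldots,P_3$, and a second cap.

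\subsection*{Regluing}
Let $V=\FF^2$, and let $\Gamma=V\rtimes\GL(V)$ be its affine group. Reglue each
of the eleven blocks using proposition~\ref{prop:reglue}. By part~(1) of that
proposition, the ambient handlebodies, products, and cobordisms $N_j$ are
unchanged. So we obtain two knots in $S^3$, and these are $K_1$ and $K_2$. We
keep the same names for the reglued blocks, which are $m$-barriers with
connected boundary. Let $X_i$ be the exterior of $K_i$.

\textit{Orient $K_1$ so that its arcs $\alpha$ run from bottom to top, and
orient $K_2$ so that its arcs $\alpha$ run from top to bottom.}

The surface between two consecutive blocks is called an \textit{interface.} The
interfaces of $X_1$ are four copies of $F$, and those of $X_2$ are
$G_0,\ldots,G_4$. Each is connected, has positive genus, and has Euler
characteristic $-2h$.

\begin{lemma}
\textup{(i)} Let $G$ be an interface, and assign $I$ or $-I$ to each of its
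boundary circles. There is a local system on $G$ with fiber $V$ and these
boundary monodromies.

\textup{(ii)} There is a local system on $B_j$ with fiber $V$, with monodromy
$-I$ around $\alpha$ and either prescribed monodromy $\pm I$ around $\beta$, such
that $\dim H^1(B_j,F;V)\geq 2n_j$ when $F$ is either the top or the bottom.
\label{lem:localsystems}
\end{lemma}

\begin{proof}
Part~(i) holds because $G$ has positive genus and $-I$ is the commutator of
$\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

For~(ii), consider first the model block. Its group is the amalgam of
$\pi_1(F)$ and $n_j$ trefoil groups along the meridian of $\alpha$. Represent
$\pi_1(F)$ as in~(i), and send all meridians of the trefoils to $-I$. The
elements of $H^1(B_j,F;V)$ correspond to the lifts of this representation to
$\Gamma$ that have no translational part on $\pi_1(F)$. On each trefoil, such a
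lift is a pair of Fox $3$-colorings with a given arc colored $0$. These form a
$2$-dimensional space, so the total dimension is $2n_j$.

By proposition~\ref{prop:reglue}(2), two homomorphisms $\pi_1(W_0)\to\Gamma$ and
$\pi_1(W_1)\to\Gamma$ that agree on $\Sigma$ before the regluing still agree
after it. So the representation and all of its lifts persist.
\end{proof}

\section{A tunnel system for $K_1\# K_2$}
\label{sec:upper}

\begin{proposition}
$t(K_1\# K_2)\leq 20n+8$.
\label{prop:upper}
\end{proposition}

\begin{proof}
We assemble $X_1$ and $X_2$ side by side, gluing them along meridional annuli as
we go, and count the $1$-handles. After each step, the boundary will consist of
two copies of $F$, a \textit{first side} and a \textit{second side,} joined
$\alpha$ to $\alpha$ and $\beta$ to~$\beta$.

Begin with the two bottom caps, glued along the annuli around their arcs. The
cap of $X_1$ is made from a $0$-handle, $h+2$ $1$-handles, and a $2$-handle.
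Relative to its annulus, the cap of $X_2$ is made from $h+1$ $1$-handles and a
$2$-handle. Now add $P_0$, $B_1$, $P_1$, $B_2$, $P_2$, $B_3$, $P_3$, in that
order, as follows.

To add $P_j$, attach its bottom to the second side, and glue its annuli around
$\alpha$ and $\beta$ to a collar on the first side. This adds one $1$-handle and
one $2$-handle. The second side is now the top of $P_j$.

To add $B_j$, attach its bottom to the first side. Also attach the $n_j$ annuli
around its minima to the $n_j$ annuli around the cocores in the top of
$P_{j-1}$, in their order along the knots. The lower half-block of $B_j$ is then
attached along all of $R_0$, so it contributes exactly $n_j$ $1$-handles. The
upper half-block contributes only $2$-handles. Along $\alpha$ the maxima
alternate with the minima, beginning with a maximum. So the annuli around the
maxima join the circles of $\partial G_j$ at $x_{2i-2}$ and $x_{2i-1}$. Together
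with $G_j$, they form a copy of the bottom of $P_j$. This is the new second
side, and the top of $B_j$ is the new first side.

Finally, attach the two top caps to the two sides, leaving the annuli around
their arcs unglued. Each adds one $1$-handle and some handles of higher index.

We have glued $X_1$ to $X_2$ along a single meridional annulus, namely the part
of $\partial X_i$ outside the top cap. The gluing reverses the directions of the
knots, and we identify the meridians so that it is compatible with the ambient
orientations. The result is thus the exterior of $K_1\# K_2$. It has a handle
decomposition with one $0$-handle and
\[ (2h+3)+4+(n_1+n_2+n_3)+2=20n+9 \]
$1$-handles, and therefore a Heegaard splitting of genus $20n+9$.
\end{proof}

\section{Chambers}
\label{sec:chambers}

We turn to the lower bounds. Let $J$ be one of $K_2$, $K_2^r$, or $-K_2$. Let
$M$ be the exterior of $K_1\# J$, and let $t$ be the tunnel number of
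$K_1\# J$. \textit{From now on we assume that $t<3h=21n$,} since otherwise the
lower bounds hold already. We have
\[ M=X_1\cup(\Omega\times S^1)\cup X_2\ , \]
where $\Omega$ is a pair of pants with boundary circles $c_0$, $c_1$, and $c_2$.
Here $c_0\times S^1=\partial M$ and $c_i\times S^1=\partial X_i$ for $i=1,2$, and
the fibers $\{x\}\times S^1$ are meridians.

Thicken each interface $G$ to $G\times I$, so that the blocks become disjoint.
Let $M_0$ be the union of $\Omega\times S^1$ and these products. It is the
closure of the complement of the blocks. Neither $\Omega\times S^1$ nor any
$G\times I$ has a compressing disk whose boundary meets the annuli
$\partial G\times I$ in at most one arc. By an outermost arc argument,
$\partial M_0$ is incompressible in $M_0$. Hence the boundary of each block is
incompressible in~$M$.

We use the untelescoping theorem of Scharlemann and A. Thompson \cite{ST},
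together with the Euler characteristic formula of \cite[Lemma~2]{SS1} (see also
\cite[Theorem~2.1]{Li}). Applied to a minimal Heegaard splitting of $M$, it
reads as follows.

\begin{theorem}[Scharlemann-Thompson]
There is a closed incompressible surface $\F\subset M$, possibly disconnected or
empty, which cuts $M$ into a sequence of connected pieces $C$ with the following
properties.
\begin{enumerate}
\item Each $C$ has a Heegaard surface $S_C$ of genus at most $t+1$, which
separates $\partial C$ into a lower part $\partial_-C$ and an upper part
$\partial_+C$. Every compressing curve for the lower side of $S_C$ meets every
compressing curve for the upper side.
\item Each component of $\F$ lies in the upper boundary of one piece and in the
lower boundary of a later piece.
\item $t=\sum_C a(C)$, where
$a(C)=\frac12\big(\chi(\partial_-C)-\chi(S_C)\big)$.
\end{enumerate}
\label{thm:untelescope}
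\end{theorem}

We call the pieces \textit{chambers.} They are irreducible. Each $S_C$ and each
component of $\F$ has $\chi\geq -2t\geq -m$.

\begin{lemma}
$\F$ can be isotoped off all of the blocks.
\label{lem:off}
\end{lemma}

\begin{proof}
Minimize the number of circles in which $\F$ meets the boundaries of the blocks.
The circles are then essential in both surfaces. So each piece of $\F$ in a
block is incompressible with $\chi\geq -m$, and is boundary-parallel. By
minimality these pieces are all closed, and they can be pushed out of the block.
\end{proof}

The next proof is a labeling argument of the kind used by Bachman, Schleimer,
and E. Sedgwick~\cite{BSS}.

\begin{proposition}
No chamber contains two blocks.
\label{prop:oneblock}
\end{proposition}

\begin{proof}
No block lies in the interior of a compression body in $M$. Indeed, its boundary
would be a connected closed incompressible surface there, hence parallel to a
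negative boundary component, and such a surface bounds no submanifold of the
interior.

Let $B$ be a block in a chamber $C$, and let $S$ be a copy of $S_C$ transverse to
$\partial B$. We claim that $S\cap B$ contains a compressing curve for one side
of $S$. Scharlemann's no-nesting lemma \cite[Lemma~2.2]{Scharlemann} says that an
essential curve in a strongly irreducible Heegaard surface which bounds a disk in
the manifold is a compressing curve. So if the claim fails, every curve of
$S\cap B$ that bounds a disk in $B$ is trivial in $S$. We can then remove by
isotopy all circles of $S\cap\partial B$ that are trivial in $\partial B$. This
changes $S\cap B$ only by discarding components and capping off boundary circles.
The remaining components are incompressible in $B$ and have $\chi\geq -m$, so
they are boundary-parallel. Thus $S$ can be isotoped off $B$, which puts $B$ in
a compression body. This proves the claim.

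Suppose that $C$ contains blocks $B$ and $B'$. Sweep out $C$ by copies $S_u$ of
$S_C$, in general position with respect to $\partial B\cup\partial B'$. At a
regular level, both $S_u\cap B$ and $S_u\cap B'$ contain compressing curves.
Since $B$ and $B'$ are disjoint, theorem~\ref{thm:untelescope}(1) shows that all
of these curves compress to one and the same side. Label $u$ by that side. A
critical level is tangent to only one of $\partial B$ and $\partial B'$. The
compressing curves in the other block persist across it, so the label never
changes.

However, $B$ meets the spines of both compression bodies, by the first paragraph.
A small circle linking an edge of a spine inside $B$ shows that the label is
``lower'' near one end of the sweepout and ``upper'' near the other. This is a
contradiction.
\end{proof}

\section{Layers and regions}
\label{sec:layers}

Isotope $\F$ in $M_0$ to meet the annuli $\partial G\times I$ minimally. We apply
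the classification of incompressible surfaces in $I$-bundles and circle bundles
\cite{Waldhausen,Jaco}. After a further isotopy, $\F$ meets each $G\times I$ in
parallel copies of $G$, and meets $\Omega\times S^1$ in $\Lambda\times S^1$, where
$\Lambda$ is a system of disjoint arcs and essential circles in $\Omega$. By
proposition~\ref{prop:oneblock}, $\F$ contains at least one copy of each
interface.

\begin{definition}
The \textit{layers} are the pieces into which $\F$ cuts $X_1$ and $X_2$. The
\textit{regions} are the pieces into which $\Lambda$ cuts $\Omega$. The
\textit{edges} are the arcs into which $\Lambda$ cuts $c_1\cup c_2$.
\end{definition}

The layers of $X_i$ form a linear sequence. Each is a product $G\times I$ or a
block with collars added, and the copies of interfaces in its boundary are its
\textit{faces.} Each chamber $C$ is a union of layers $Z$ and pieces
$\omega\times S^1$, where $\omega$ is a region, glued along annuli $e\times S^1$,
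where $e$ is an edge. We write $\partial_-Z$, $\partial_-\omega$, and
$\partial_-e$ for the parts that correspond to $\partial_-C$.

Let $Y$ be a space with a specified lower boundary $\partial_-Y$, and let $L$ be
a local system of $\FF$-vector spaces on $Y$. Put
\[ r(Y;L)=\frac{\dim H^1(Y,\partial_-Y;L)-\dim H^0(Y,\partial_-Y;L)}
{\operatorname{rank}L}\ . \]
We omit $L$ when it is the constant system $\FF$. The Heegaard splitting of $C$
gives a handle decomposition relative to $\partial_-C$, in which $a(C)$ is the
number of $1$-handles minus the number of $0$-handles. Consequently
\begin{equation}
a(C)\geq r(C;L)\quad\text{for every local system $L$ on $C$.}
\label{eq:morse}
\end{equation}

\begin{proposition}
In each $X_i$, one cap has its face in the upper boundary of its chamber, the
other cap has its face in the lower boundary, and every other layer has one upper
face and one lower face. Each chamber contains at most one layer of $X_i$.
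\label{prop:monotone}
\end{proposition}

\begin{proof}
Each face is upper for one of the two adjacent layers and lower for the other.
Call a layer a \textit{source} if it has no lower face. Each $X_i$ has at least
one source.

Let $L$ be the rank one local system on $M$ in which meridians act by $-1$. Every
union of fibers is acyclic with these coefficients. By the Mayer-Vietoris
sequence, $r(C;L)$ is the sum of the numbers $r(Z;L)$ over the layers of $C$.
These numbers are nonnegative, since $H^0$ vanishes. For a source we have
$r(Z;L)\geq-\chi(Z)$, and $-\chi(Z)$ is $h$ for a cap and $2h$ for any other layer.

Since $t<3h$, inequality~\eqref{eq:morse} shows that each $X_i$ has just one
source, and that it is a cap. This gives the first statement. The second follows
from theorem~\ref{thm:untelescope}(2), because as we move away from the source,
successive layers lie in successively later chambers.
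\end{proof}

\section{Counting $1$-handles}
\label{sec:counting}

For a region or an edge $y$, put $s(y)=\chi(\partial_-y)-\chi(y)$. For a layer
$Z$, let $\widehat Z$ be the space obtained by collapsing each fiber in $Z$ to a
point. It is homeomorphic to the corresponding part of $S^3$, so it is a product,
a handlebody, or one of the $N_j$. Define
\[ q(C)=\sum_\omega s(\omega)-\sum_e s(e)+\sum_Z r(\widehat Z)\ , \]
where the sums are over the regions, edges, and layers of $C$.

\begin{lemma}
$a(C)\geq q(C)$ for every chamber, and $\sum_C q(C)=20n-1$.
\label{lem:baseline}
\end{lemma}

\begin{proof}
Let $\widehat C$ be obtained from $C$ by collapsing every fiber. The map
$C\to\widehat C$ is surjective on fundamental groups and bijective on the
components of the lower boundary, so $r(C)\geq r(\widehat C)$. Now $\widehat C$
is the union of the regions and the spaces $\widehat Z$, glued along the edges.
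The Mayer-Vietoris sequence in degrees $0$ and $1$ gives
\[ r(\widehat C)\geq\sum_\omega r(\omega)-\sum_e r(e)+\sum_Z r(\widehat Z)\ . \]
Since $r(\omega)\geq s(\omega)$ and $r(e)=s(e)$, the first assertion follows
from~\eqref{eq:morse}.

Each arc of $\Lambda$ is lower boundary on exactly one of its sides. So the sum
of $s(\omega)$ over all regions is $-\chi(\Omega)=1$, and the sum of $s(e)$ over
all edges is $-\chi(c_1\cup c_2)=0$. By proposition~\ref{prop:monotone}, we have
$r(\widehat Z)=0$ whenever $\widehat Z$ is a product. The two source caps
contribute $h-1$ each, and the other two caps contribute $0$. By~\eqref{eq:Nj},
the four $N_j$ together contribute $n_1+n_2+n_3$, whichever cap of $X_2$ is the
source. The total is $1+2(h-1)+6n=20n-1$.
\end{proof}

This count ignores the bridges of $K_1$, and we now bring them in. Let $C_j$ be
the chamber that contains $B_j$. Let $e_j\subset c_1$ be the edge corresponding
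to the arc $\alpha$ of $B_j$, and let $\omega_j$ be the region adjacent to $e_j$.

\begin{lemma}
$a(C_j)\geq q(C_j)+n_j-s(\omega_j)$.
\label{lem:bridges}
\end{lemma}

\begin{proof}
By propositions~\ref{prop:oneblock} and~\ref{prop:monotone}, the layers of $C_j$
are $B_j$ and at most one product layer of $X_2$. Every edge of $C_j$ therefore
has exactly one lower endpoint, and $q(C_j)=\sum_\omega s(\omega)$.

We construct a local system $L$ on $C_j$ with fiber $V$. On $\omega_j\times S^1$,
pull back the system on $S^1$ with monodromy $-I$. On every other
$\omega\times S^1$, use the constant system. By lemma~\ref{lem:localsystems},
this extends over the layers in such a way that $r(B_j;L)\geq n_j$.

Each annulus $e\times S^1$ deformation retracts to its lower boundary. So
$H^*(C_j,\partial_-C_j;L)$ is the direct sum of the relative cohomology groups of
the pieces. The product layer and $\omega_j\times S^1$ contribute nothing, and
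each other region $\omega$ contributes at least $s(\omega)$ to $r(C_j;L)$. Thus
\[ a(C_j)\geq r(C_j;L)\geq n_j+\sum_{\omega\neq\omega_j}s(\omega)\ .\qedhere \]
\end{proof}

The chambers $C_1$, $C_2$, and $C_3$ are distinct, so the two lemmas combine to
give
\begin{equation}
t\;\geq\;20n-1+\sum_{j=1}^3\max\{0,\;n_j-s(\omega_j)\}\ .
\label{eq:total}
\end{equation}

\section{Three arcs in a pair of pants}
\label{sec:planarity}

So far the orientation of $J$ has played no role. It enters when we estimate the
numbers $s(\omega_j)$.

For $i=1,2,3$, the annuli of $\partial G_i\times I$ at the points
$x_0,\ldots,x_{2n_i}$ project to $2n_i+1$ disjoint arcs of $c_2$. We call these
the \textit{gates of type~$i$.} The gates of each type occur consecutively among
all the gates on $c_2$. Since $C_j$ has at most one layer of $X_2$, and that layer
is a product, all gates met by $\omega_j$ have the same type. Let $p_j$ be their
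number.

Regard $\Omega$ as a $2$-sphere with three holes.

\begin{lemma}
\textup{(i)} $s(\omega_j)\leq p_j/2+3$.

\textup{(ii)} Two of the regions $\omega_j$ meet at most two common gates.

\textup{(iii)} If $J$ is $K_2^r$ or $-K_2$, then it is impossible for $\omega_j$
to meet a gate of type~$j$ for all three values of $j$.
\label{lem:planar}
\end{lemma}

\begin{proof}
The region $\omega_j$ has at most two edges on $c_1$, and at most $p_j+2$ on
$c_2$. Each edge has exactly one endpoint in $\partial_-\omega_j$, so
$\chi(\partial_-\omega_j)\leq p_j/2+2$. Each complementary disk of $\omega_j$ in
the $2$-sphere contains one of the three holes, so $\chi(\omega_j)\geq -1$. This
proves~(i).

Suppose that two regions meet three common gates. Then the two regions, the hole
bounded by $c_2$, and the three gates give an imbedding of the complete bipartite
graph $K_{3,3}$ in the $2$-sphere. This proves~(ii).

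For~(iii), orient $\Omega$ so that the boundary orientations of $c_1$ and $c_2$
agree with the directions of the summands $K_1$ and $J$. The edges $e_1$, $e_2$,
$e_3$ occur on $c_1$ in that cyclic order. When $J$ is $K_2^r$ or $-K_2$, its arcs
$\alpha$ run from bottom to top, so the gates of types $1$, $2$, $3$ occur on $c_2$
in that cyclic order as well. If each $\omega_j$ met a gate of type $j$, there
would be three disjoint arcs in $\Omega$, the $j$-th joining $e_j$ to a gate of
type $j$. Filling the hole bounded by $c_0$ makes $\Omega$ an annulus. But three
disjoint spanning arcs of an annulus meet its two boundary circles, with their
boundary orientations, in opposite cyclic orders.
\end{proof}

\begin{reversaltheorem}
For every $n\geq 1$ there are oriented knots $K_1$ and $K_2$ in $S^3$ such that
\[ 20n-1\;\leq\; t(K_1\# K_2)\;\leq\; 20n+8\ , \]
while both $t(K_1\# K_2^r)$ and $t(K_1\#(-K_2))$ are at least $21n-14$.
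\label{thm:main}
\end{reversaltheorem}

\begin{proof}
Take the knots of section~\ref{sec:knots}. The upper bound is
proposition~\ref{prop:upper}. For the lower bounds we may assume that $t<21n$, so
that \eqref{eq:total} holds. It gives $t\geq 20n-1$ in all cases. Now let $J$ be
$K_2^r$ or $-K_2$.

Suppose first that the regions $\omega_j$ together meet gates of all three types.
Then $\omega_j$ meets gates of type $\sigma(j)$ for some permutation $\sigma$. By
lemma~\ref{lem:planar}(iii), $\sigma$ is not the identity, so $\sigma(j)<j$ for
some $j$. For this $j$ we have $p_j\leq 2(n_j-n)+1$, and
lemma~\ref{lem:planar}(i) gives
\[ n_j-s(\omega_j)\geq n-4\ . \]

Suppose instead that they meet gates of at most two types. They then meet at most
$(2n_2+1)+(2n_3+1)=10n+2$ gates in all. By lemma~\ref{lem:planar}(ii), we have
$p_1+p_2+p_3\leq 10n+8$, and lemma~\ref{lem:planar}(i) gives
\[ \sum_{j=1}^3\big(n_j-s(\omega_j)\big)\geq 6n-(5n+4)-9=n-13\ . \]

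In either case, \eqref{eq:total} shows that $t\geq 21n-14$.
\end{proof}

\end{document}
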